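\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\bS}{\mathbf S}

\title[The spectrum of the Fox--Li operator]
{The spectrum of the Fox--Li operator by a Wiener--Hopf method with exponential factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines the asymptotic distribution of the eigenvalues of the Fox--Li operator, the convolution with \(e^{i\omega x^2}\) on a finite interval which describes a laser cavity. The eigenvalue problem is a triangular Wiener--Hopf equation with exponential factors, in which infinitely many undamped waves pass between the two ends. We prove that the number of eigenvalues of modulus greater than \(r\) is asymptotic to \(3(\omega/2)^{2/3}(\log 1/r)^{1/3}\), that their arguments become uniformly distributed, and that the spectrum tends to the closed unit disc. We also find the dominant eigenvalues. Vainshtein's classical formula for them holds only on average: its constant has to be replaced by an explicit almost periodic function of \(\sqrt\omega\).
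\end{abstract}

\keywords{Wiener--Hopf equations, Fox--Li operator, non-self-adjoint spectral asymptotics}
\maketitle

\section{Introduction}

A convolution equation on a finite interval leads to a Wiener--Hopf equation whose matrix is triangular and contains the factors \(e^{\pm i\alpha L}\). Kisil \cite{Kisil} solves such equations by passing repeatedly from one end of the interval to the other; for related methods see \cite{Antipov,Review}. Her convergence proof needs a long interval and a symbol without zeros in a strip, so that every wave is damped on its way across. It does not reach resonant problems, where the waves are undamped and the main task is to locate the parameters at which the equation is singular. The aim of this paper is to solve the best known problem of that kind.

More precisely, we find the behaviour as \(\omega\to\infty\) of the eigenvalues of the operator of Fox and Li \cite{FoxLi},
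\[
(\mathcal F_\omega u)(x)=\sqrt{\frac{\omega}{\pi i}}\int_{-1}^1 e^{i\omega(x-y)^2}u(y)\,dy ,\qquad u\in L^2(-1,1).
\]
Eigenvalues are counted with algebraic multiplicity. The main result, Theorem~\ref{thm:weyl}, says that for \(0<r<1\)
\begin{equation}\label{eq:law}
\#\{\lambda:|\lambda|>r\}\sim 3\Bigl(\frac\omega2\Bigr)^{2/3}\Bigl(\log\frac1r\Bigr)^{1/3},
\end{equation}
with uniformly distributed arguments. For comparison, about \(4\omega/\pi\) singular values are close to \(1\). Theorem~\ref{thm:dom} gives the eigenvalues nearest to the unit circle:
\begin{equation}\label{eq:dom}
\log\lambda_n=-\frac{2\pi^3 i\,n^2}{\bigl(L+\beta_{(-1)^n}(L)\bigr)^2}+O(L^{-4}),\qquad L=\sqrt{32\pi\omega}.
\end{equation}
The functions \(\beta_{\pm1}\) are explicit, almost periodic and not constant.

The problem has a long history. Vainshtein \cite{Vain} argued, from the reflection of a single wave at the open end of a waveguide, that the leading eigenvalues lie on a spiral. His formula is \eqref{eq:dom} with \(\beta_{\pm1}\) replaced by \(-2(1+i)\zeta(\frac12)\), which is their mean value. Landau \cite{Landau} proved that every point of the unit circle is an approximate eigenvalue, but the operator is far from normal \cite{TE}, so this does not locate the spectrum. The closest rigorous work concerns the singular values and related operators \cite{BBIN} and the traces of fixed powers \cite{BGHI}. The survey \cite{BGI} presents the eigenvalues as a challenge which Wiener--Hopf theory had not met. To our knowledge neither the order of growth in \eqref{eq:law}, nor the limit of the spectrum, nor the asymptotics of any one eigenvalue had been established.

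The argument has four steps.
\begin{enumerate}
\item One scalar factorisation expresses the Fredholm determinant through sums over finite sets of waves.
\item These sums are expanded one wave at a time, in the spirit of pole removal.
\item No step of the expansion involves serious cancellation.
\item The largest term is found from an explicitly solvable variational problem.
\end{enumerate}
The sums have the form of multisoliton tau functions, and the last step follows Lax and Levermore \cite{LL}. In their work all terms are positive. Here the terms have rapidly varying phases, and the third step is the main difficulty. It combines an approximate maximum principle, which comes from the curvature of the phases \(L\sqrt j\), with a differential equation of the kind found by Its, Izergin, Korepin and Slavnov \cite{IIKS}.

Section~\ref{sec:prelim} fixes the notation and lists the known results that we use. The determinant is computed in Section~\ref{sec:det} and cancellation is excluded in Section~\ref{sec:cancel}. Sections~\ref{sec:weyl} and~\ref{sec:dom} contain the two theorems.

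\section{Preliminaries}\label{sec:prelim}

\subsection{The Wiener--Hopf equation}
With \(L=\sqrt{32\pi\omega}\), a linear change of variable turns \(\mathcal F_\omega\) into the convolution on \((0,L)\) with
\[
k(x)=(8\pi^2i)^{-1/2}e^{ix^2/8\pi},\qquad \int k(x)e^{i\alpha x}dx=e^{-2\pi i\alpha^2}.
\]
On the whole line this convolution is a unitary operator \(U\) without eigenvalues. If \(u\) is a normalised eigenfunction on \((0,L)\), extended by zero, then
\begin{equation}\label{eq:loss}
\|(U-\lambda)u\|^2=1-|\lambda|^2,
\end{equation}
so \(|\lambda|<1\). Write
\[
z=1/\lambda=e^{2\pi i\mu},\qquad \sigma(\alpha)=1-e^{2\pi i(\mu-\alpha^2)} .
\]
Half-range transforms at \(0\) and \(L\) put the eigenvalue problem in the form studied in \cite{Kisil}:
\[
\begin{pmatrix}\Phi_-^{(0)}\\ \Phi_-^{(L)}\end{pmatrix}=
\begin{pmatrix}\sigma(\alpha)&e^{i\alpha L}\\ e^{-i\alpha L}&0\end{pmatrix}
\begin{pmatrix}\Psi_+^{(0)}\\ \Psi_+^{(L)}\end{pmatrix}.
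\]
We work with the Fredholm determinant \(D(z,L)=\det(I-z\mathcal F_\omega)\). Using the kernel \(Lk(L(x-y))\) on \((0,1)\), we see that \(D\) is entire in both \(z\) and \(L\).

\subsection{The scalar factorisation}
The symbol \(\sigma\) has no limit along the real axis, so we factorise it on a rotated line. For \(\pi/6\le\vartheta\le\pi/3\) let
\[
\Gamma=e^{-i\vartheta}\mathbb R,\quad \Pi=\{\im(e^{i\vartheta}\alpha)>0\},\quad
\Omega_\vartheta=\mathbb C\setminus\bigl(\mathbb Z+e^{-2i\vartheta}[0,\infty)\bigr).
\]
For \(\mu\in\Omega_\vartheta\) the function \(\sigma\) is even and non-zero on \(\Gamma\), so its index is zero, and \(\log\sigma\) has Gaussian decay. Put
\[
\sigma_+(\alpha)=\exp\frac1{2\pi i}\int_\Gamma\frac{\log\sigma(t)}{t-\alpha}\,dt,\qquad\alpha\in\Pi .
\]
In \(\overline\Pi\), the function \(\log\sigma_+\) and its first derivatives in \(\alpha\) and \(\mu\) are \(O((1+|\alpha|)^{-1})\). The identity \(\sigma_+(\alpha)\sigma_+(-\alpha)=\sigma(\alpha)\) continues \(\sigma_+\) to an entire function with \(|\sigma_+|\le Ce^{2\pi|\alpha|^2}\). Its zeros are simple and lie at \(-\kappa_j\), where
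\[
\kappa_j=\sqrt{\mu+j}\in\Pi,\qquad j\in\mathbb Z .
\]
We have \(\kappa_j=\sqrt j+\mu/(2\sqrt j)+O(j^{-3/2})\) as \(j\to+\infty\), \(\kappa_j\sim i\sqrt{|j|}\) as \(j\to-\infty\), and \(|\kappa_j+\kappa_k|\ge c(|\kappa_j|+|\kappa_k|)\). These estimates are locally uniform in \(\mu\). Unless stated otherwise, \(\vartheta=\pi/4\).

\subsection{Known results}

\textbf{(A)} \cite{BC}. Let \(s\) be even and non-zero on \(\mathbb R\), with \(s-1\) in the Schwartz class. Let \(s(\xi)=s_+(\xi)s_+(-\xi)\) be its Wiener--Hopf factorisation and \(\varrho\) the inverse Fourier transform of \(\log s\). The convolution operator with symbol \(s\) on \(L^2(0,\ell)\) has determinant
\[
\exp\Bigl(\ell\varrho(0)+\int_0^\infty x\varrho(x)^2dx\Bigr)\det(I-H^2),
\]
where \(H\) acts on \(L^2(0,\infty)\) with kernel \(\frac1{2\pi}\int(s_+^2/s-1)e^{i\xi(x+y+\ell)}d\xi\).

\textbf{(B)} \cite{SS}. For trace class operators, \(|\det(I+H)|\le\det(I+|H|)\) and \(\det(I+|H_1+H_2|)\le\det(I+|H_1|)\det(I+|H_2|)\).

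\textbf{(C)} Let \(f\) be holomorphic in a bounded domain with \(\log|f|\le B\), and let \(\log|f|\ge-B\) at some point of a compact subset. By Jensen's formula and Harnack's inequality, in a fixed neighbourhood of that subset
\[
\log|f(x)|=\sum_{i=1}^n\log|x-a_i|+u(x),\qquad n\le CB,\quad |u|\le CB .
\]
Here the \(a_i\) are zeros of \(f\), \(u\) is harmonic, and \(C\) depends only on the two sets. In particular the \(L^2\) norm of \(\log|f|\) on the subset is \(O(B)\). We also use this after rescaling.

\textbf{(D)} \cite[Theorem 4.1.9]{Hor}. A sequence of subharmonic functions in a domain, locally bounded above, either tends to \(-\infty\) locally uniformly or has a subsequence converging in \(L^1_{\rm loc}\).

\section{Edge waves and the determinant}\label{sec:det}

For a rapidly decreasing sequence of weights \(v=(v_j)_{j\in\mathbb Z}\) define
\[
H[v]=-ie^{i\vartheta}\sum_jv_j\,e_j\otimes e_j,\qquad
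\bS[v]=\Bigl(\frac{\sqrt{v_j}\sqrt{v_k}}{\kappa_j+\kappa_k}\Bigr)_{j,k}.
\]
Here \(e_j(x)=\exp(ie^{i\vartheta}\kappa_jx)\), and \(e_j\otimes e_j\) has kernel \(e_j(x)e_j(y)\) on \((0,\infty)\). The two operators have the same non-zero eigenvalues. Put \(b_\nu(\alpha)=(\alpha-\nu)/(\alpha+\nu)\), and write \(vb_\nu\) for the weights \(v_jb_\nu(\kappa_j)\). Cauchy's determinant formula gives
\[
\tau[v]:=\det(I+H[v])=\sum_{T\subset\mathbb Z\ \rm finite}c_T[v],\qquad
c_T[v]=\prod_{j\in T}\frac{v_j}{2\kappa_j}\prod_{\substack{j,k\in T\\ j<k}}b_{\kappa_k}(\kappa_j)^2 .
\]
If \(\tilde v\) denotes \(v\) with \(v_N\) replaced by zero, then
\begin{align}
\tau[v]&=\tau[\tilde v]+\frac{v_N}{2\kappa_N}\tau[vb_{\kappa_N}^2],\label{eq:remove}\\
\tau[vb_\alpha]&=\tau[-v]+\sum_j\frac{v_j\,\tau[vb_{\kappa_j}]}{\alpha+\kappa_j}.\label{eq:poles}
\end{align}
The first identity sorts the sets \(T\) according to whether they contain \(N\). The second is the partial fraction expansion in \(\alpha\) for finitely many weights, and the general case follows in the limit.

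\begin{prop}
Let
\[
v_j^0=\frac{\sigma_+(\kappa_j)^2e^{i\kappa_jL}}{\sigma'(\kappa_j)}=\frac{\sigma_+(\kappa_j)^2e^{i\kappa_jL}}{4\pi i\kappa_j}.
\]
For \(\mu\in\Omega_\vartheta\) and \(0<\arg L<\pi/2\),
\begin{equation}\label{eq:D}
D(e^{2\pi i\mu},L)=e^{d_0(\mu)+Ld_1(\mu)}\,\tau[v^0]\,\tau[-v^0],
\end{equation}
where \(d_0,d_1\) are holomorphic in \(\Omega_\vartheta\) and independent of \(L\).
\end{prop}

\begin{proof}
For \(L=e^{i\vartheta}\ell\) with \(\ell>0\), apply (A) to \(s(\xi)=\sigma(e^{-i\vartheta}\xi)\). The function \(s_+^2/s-1\) is bounded on large semicircles passing between its poles \(e^{i\vartheta}\kappa_j\), and tends to zero in sectors about the real axis. Closing the contour gives \(H=-H[v^0]\). Both sides of \eqref{eq:D} are holomorphic in \(L\) in the open quadrant.
\end{proof}

Since
\[
\sum_{k\ge1}\frac{k^{-3/4}}{\sqrt j+\sqrt k}\le\int_0^\infty\frac{x^{-3/4}dx}{\sqrt j+\sqrt x}=2\pi j^{-1/4},
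\]
Schur's test with the vector \((j^{-1/2})\) gives
\begin{equation}\label{eq:hilbert}
\Bigl\|\Bigl(\frac1{4\pi(jk)^{1/4}(\sqrt j+\sqrt k)}\Bigr)_{j,k\ge1}\Bigr\|\le\frac12 .
\end{equation}
Hence \(\|\bS[v]\|\le2/3\) whenever, for some \(j_0\ge1\) and a small enough \(\eta\),
\begin{equation}\label{eq:small}
\sum_{j<j_0}|v_j|\le\eta,\qquad
|v_j|\le\frac{1+\eta}{4\pi\sqrt j}\ \text{ and }\ |\kappa_j-\sqrt j|\le\eta\quad(j\ge j_0).
\end{equation}
Indeed, the rows and columns with index below \(j_0\) have Hilbert--Schmidt norm \(O(\sqrt\eta)\).

From now on \(L\) is large and positive, and
\[
J=L^{2/3}.
\]
Until the end of Section~\ref{sec:weyl} we replace \(L\) in the exponentials by \(L+i\varepsilon\), \(0<\varepsilon<L^{-2}\), without changing the notation. This makes the weights rapidly decreasing. No constant will depend on \(\varepsilon\).

Fix \(A\ge1\) and a compact subset \(\K\) of the strip \(0<\re\mu<1\) containing \(\mu_*=\frac12+i\). Let \(0\le N\le AJ\) be an integer and \(T\subset\{0,\dots,N-1\}\). Let \(Q\) be either \(Q_T=\prod_{k\in T}b_{\kappa_k}\) or, if \(N\ge1\) and \(N-1\notin T\), the function \(Q_T(\alpha)/(\alpha+\kappa_{N-1})\). Call \(j\) \emph{active} if \(j<0\) or \(j\ge N\). We call the weights
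\[
v_j=s\,v_j^0\,\frac{Q(\kappa_j)}{Q(-\kappa_j)}\quad(j\text{ active}),\qquad v_j=0\quad(\text{otherwise}),\qquad s=\pm1,
\]
\emph{admissible of level \(N\)}. Constants may depend on \(A\) and \(\K\), but not on the choice of admissible weights.

Up to sign, \(Q(\alpha)/Q(-\alpha)\) is a product of at most \(2N\) factors \(b_{\kappa_k}(\alpha)\). In the strip \(|\arg\kappa_j|<\pi/4\) for \(j\ge0\), so \(|b_{\kappa_k}(\kappa_j)|\le1\) for \(j,k\ge0\). Therefore, on \(\K\),
\begin{equation}\label{eq:vbound}
|v_j|\le\frac{Ce^{CL/\sqrt{j+1}}}{\sqrt{j+1}}\quad(j\ge0),\qquad |v_j|\le e^{-cL\sqrt{|j|}}\quad(j<0),
\end{equation}
with \(C\) independent of \(A\).

\begin{lem}\label{lem:size}
Let \(v\) be admissible, possibly multiplied by one factor \(b_\nu\) with \(\nu=\kappa_{-1}\) or \(|\nu|\le\frac12\min|\kappa_j|\). For large \(L\):
\begin{enumerate}
\item[(a)] \(\log|\tau[v]|\le CJ^2\) on \(\K\). If \(N=\lfloor AJ\rfloor\), then \(\log|\tau[v]|\le C'J^2/A\) with \(C'\) independent of \(A\).
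\item[(b)] \(\bigl|\log|\tau[v]|\bigr|\le C\log L\) at \(\mu=\mu_*\).
\item[(c)] \(\log|D(z,L)|\le C_RJ^2\) for \(|z|\le R\).
\end{enumerate}
Moreover \(H[v^0]\) has a limit in trace norm as \(\varepsilon\to0\), so \eqref{eq:D} extends to real \(L\).
\end{lem}

\begin{proof}
We divide the sum \(H[v]\) into parts and use (B). The terms with \(j<0\) have total trace norm \(O(1)\). The terms with \(0\le j<J\), taken one at a time, contribute at most \(\sum_{j<J}CL/\sqrt{j+1}\le CJ^2\) to \(\log|\tau|\).

For \(j\ge L^4\) write the \(j\)th term as \(e^{iL\sqrt j}G(j)\), with the real \(L\) in the first factor. The operator function \(G(x)\) is holomorphic for \(|x|>L^4/2\) in a fixed sector about the positive axis, with trace norm \(O(1/|x|)\). So \(\|G'(x)\|_1=O(x^{-2})\). Comparison with an integral gives \(\sum_{1\le j\le n}e^{iL\sqrt j}=O(L\sqrt n)\). By partial summation this part converges in trace norm, uniformly in \(\varepsilon\), and has trace norm \(O(1)\). This also proves the last assertion.

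Divide the remaining indices into \(O(\log L)\) blocks \(r\le\sqrt j<6r/5\). In one block write \(e_j=e^{-p_jx}\) and put \(p=-ie^{i\vartheta}r\), so that \(|p_j-p|\le\frac12\re p\). Since \(\|x^ne^{-px}/n!\|\le(\re p)^{-n-1/2}\), Taylor's formula puts every \(e_j\) within \(C2^{-n}r^{-1/2}\) of one space of dimension \(n\). By \eqref{eq:vbound}, the \(n\)th singular value of the block is at most \(Ce^{CL/r}2^{-n}\). The block therefore contributes at most \(C(1+L/r)^2\). Summing over the blocks with \(r^2\ge\max(N,J)\) proves (a).

At \(\mu_*\) condition \eqref{eq:small} holds with \(j_0=\lceil L\rceil\), and \(|v_j|\le C/|\kappa_j|\) for all \(j\). So \(H[v]\) has spectral radius at most \(2/3\) and trace norm \(O(\log L)\). This proves (b).

For \(v=\pm v^0\) the proof of the first bound in (a) works on compact subsets of every \(\Omega_\vartheta\), since a bounded number of indices contribute only \(O(L)\). A circle \(|z|=R>1\) is covered by the images of two such sets. Now (c) follows from \eqref{eq:D} and the maximum principle.
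\end{proof}

\section{Absence of cancellation}\label{sec:cancel}

We shall show that, for most \(\mu\), the two terms in \eqref{eq:remove} are not much larger than their sum. Let \(v\) be admissible, \(\mu\in\K\) and \(\tau[v]\ne0\). Define
\[
\Psi(\alpha)=\frac{\tau[vb_\alpha]}{\tau[v]},\qquad F=\sigma_+Q\Psi,\qquad \psi=e^{i\alpha L/2}F .
\]
By \eqref{eq:poles}, \(\Psi\) has residue \(v_j\Psi(\kappa_j)\) at \(-\kappa_j\). The zeros of \(\sigma_+\) cancel the poles of \(Q\Psi\), so \(F\) is entire. Also \(\Psi(0)=1\), so \(|F(0)|\le C\). Since \(\sigma'(\kappa_j)=-\sigma_+(\kappa_j)\sigma_+'(-\kappa_j)\), the residue condition is equivalent to
\begin{equation}\label{eq:interp}
\psi(-\kappa_j)=-s\,\psi(\kappa_j)\qquad(j\text{ active}).
\end{equation}
We regard even functions of \(\alpha\) as functions of \(E=\alpha^2\), and call the points \(E=\mu+j\) \emph{nodes}. A point or a circle in the \(E\)-plane is \emph{regular} if its distance from the nodes is at least \(1/10\). Put
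\[
g(E)=\Psi(\alpha)\Psi(-\alpha),\qquad P(E)=F(\alpha)F(-\alpha).
\]
Then \(P/\sigma\) equals \(g\) or \(g/(\kappa_{N-1}^2-E)\). Our aim is an upper bound for \(g\). We use the scales
\[
\delta=10^{-3},\qquad X=J^{1+\delta},\qquad Y=J^{1-\delta},\qquad W=J^{1-7\delta}.
\]

\subsection{Growth of \(F\)}
Choose a regular circle \(|\alpha|^2=R^2=2AJ+O(1)\), and let \(M\) be the maximum of \(|\Psi|\) on \(|\alpha|=R\).

\begin{lem}\label{lem:growth}
For \(|\alpha|^2\le10X\) we have \(\log|F/M|\le CX\) and
\begin{equation}\label{eq:rep}
\log\frac{|F(\alpha)|}{M}=\sum_{i=1}^n\log\frac{|\alpha-a_i|}{\sqrt X}+u(\alpha),
\end{equation}
where \(n\le CX\), \(|a_i|\le C\sqrt X\), and \(u\) is harmonic with \(|u|\le CX\).
\end{lem}

\begin{proof}
Let \(f=\alpha^{-1}e^{c_1L/\alpha}\Psi\) and \(\hat v_j=v_je^{-2c_1L/\kappa_j}\). Cauchy's formula in \(|\alpha|>R\) gives
\begin{equation}\label{eq:cauchy}
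f(\alpha)=f_0(\alpha)-\sum_{|\kappa_j|>R}\frac{\hat v_jf(\kappa_j)}{\alpha+\kappa_j},\qquad
f_0(\alpha)=\frac1{2\pi i}\oint_{|t|=R}\frac{f(t)\,dt}{\alpha-t}.
\end{equation}
As \(L/R=O(J)\), we have \(|f_0(\alpha)|\le Me^{CJ}/|\alpha|\) for \(|\alpha|^2\ge R^2+1/10\). If the constant \(c_1\) is large, then \(|e^{i\kappa_jL-2c_1L/\kappa_j}|\le1\) for the positive \(j\) in the sum. So the weights \(\hat v_j\) occurring there satisfy \eqref{eq:small}. Setting \(\alpha=\kappa_j\) in \eqref{eq:cauchy} shows that the vector \((\sqrt{\hat v_j}f(\kappa_j))\) has \(\ell^2\) norm at most \(Me^{CJ}\). By \eqref{eq:cauchy} and the Cauchy--Schwarz inequality, \(|\Psi|\le Me^{CJ}\) on a regular circle \(|\alpha|^2=100X+O(1)\).

On both circles \(|Q|=e^{O(J)}\), and on the smaller one \(|\sigma_+|\ge c\). Hence \(\log|F/M|\le CX\) inside the larger circle, while \(\log|F/M|\ge-CJ\) at a point of the smaller one. Apply (C).
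\end{proof}

\subsection{An approximate maximum principle}
The maximum principle does not apply to \(g\), which has poles at the active nodes. We remove them by comparing \eqref{eq:interp} at \(j\) and \(j+q\).

Let \(\B\) be a disc of radius \(W\) with centre \(E_0\), where \(Y/2\le|E_0|\le3X\), and let \(2\B\) be its concentric double. Fix a branch of \(\sqrt E\) near \(2\B\), and put \(F_1(E)=F(\sqrt E)\), \(F_2(E)=F(-\sqrt E)\). For integers \(k\) and \(1\le q\le J^{2\delta}\) define
\begin{align*}
h(E)&=iL\bigl(\sqrt{E+q}-\sqrt E\bigr)-2\pi ik(E-\mu),\\
\Theta(E)&=\frac{F_2(E+q)}{F_2(E)}-e^{h(E)}\frac{F_1(E+q)}{F_1(E)} .
\end{align*}
The product \(P\Theta\) is holomorphic. By \eqref{eq:interp} it vanishes at \(\mu+j\) whenever \(j\) and \(j+q\) are active.

\begin{lem}\label{lem:theta}
If \(\re h=O(X)\) on \(2\B\), then the mean over \(\B\) of
\[
\bigl|\log|\Theta|-\max(0,\re h)\bigr|
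\]
is \(O(J^{0.91})\).
\end{lem}

\begin{proof}
By \eqref{eq:rep}, the mean of \(|\nabla\log|F_i||\) over \(2\B\) is \(O(X/W)\). So the mean of \(|\log|F_i(E+q)/F_i(E)||\) over \(\B\) is \(O(J^{10\delta})\). Both of these logarithms are therefore at most \(J^{1/2}\) in modulus, outside a fraction \(O(J^{-1/5})\) of \(\B\).

On \(\B\) we have \(h''=\frac38iLqE_0^{-5/2}(1+o(1))\). Thus in one fixed direction the second derivative of \(\re h\) exceeds \(cJ^{-1-5\delta/2}\). On each line in this direction, the set where \(|\re h|\le3J^{1/2}\) has length \(O(J^{3/4+5\delta/4})\). This too is a fraction \(O(J^{-1/5})\) of \(\B\).

Off these exceptional sets one term of \(\Theta\) dominates the other, and the quantity in the lemma is at most \(J^{1/2}+1\). By \eqref{eq:rep}, the quadratic mean of \(\log|P/M^2|\) over \(\B\) is \(O(X\log J)\). Hence \(\log|P\Theta/M^2|\ge-CX\log J\) somewhere in \(\B\), while \(\log|P\Theta/M^2|\le CX\) on \(2\B\). By (C), the quadratic mean of \(\log|\Theta|\) is \(O(X\log J)\). So the exceptional sets contribute \(O(J^{-1/10}X\log J)\) to the mean.
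\end{proof}

For \(q=1\), \(k=0\) the hypothesis always holds, because then \(|h|\le CL|E_0|^{-1/2}\). A subscript \(W\) will denote convolution with a fixed smooth radial probability density, scaled to the disc of radius \(W\). Put
\[
m(r)=\max_{|E|\le r}\log|P(E)| .
\]

\begin{lem}\label{lem:max}
For \(2Y\le|E_1|\le(A+1)J\),
\[
\log|P(E_1)|\le m(2Y)+(\log|\sigma|)_W(E_1)+CJ^{1-\delta/3}.
\]
\end{lem}

\begin{proof}
Let \(w=\log|P/\sigma|\). Let \(\mathcal G\) be the Green function of \(|E|>Y\) with pole \(E_1\), extended by zero, and let \(\varpi\) be the corresponding harmonic measure on \(|E|=Y\). The function \(\varphi=\mathcal G_W\) is non-negative, harmonic near infinity, and satisfies \(|\nabla^l\varphi|\le CW^{-l}\log J\) for \(l\le2\). We have
\begin{equation}\label{eq:green}
\frac1{2\pi}\int w\,\Delta\varphi=\int w_W\,d\varpi-w_W(E_1).
\end{equation}
Now \(\log|P|\le(\log|P|)_W\) and \((\log|\sigma|)_W\ge-C\). So it is enough to bound \eqref{eq:green} from below by \(-CJ^{1-\delta/3}\).

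Use a partition of unity to write \(\varphi=\varphi_\infty+\varphi_0+\sum_{i\ge1}\varphi_i\) with non-negative terms. The term \(\varphi_\infty\) is \(\varphi\) cut off at scale \(X\): it vanishes for \(|E|\le X\) and equals \(\varphi\) for \(|E|\ge2X\). The term \(\varphi_0\) has compact support containing no node. The \(O(X/W)\) remaining terms are supported in discs \(\B\) as above with real centres, and \(|\Delta\varphi_i|\le CW^{-2}\log J\). Since \(w\) is subharmonic away from the nodes, \(\varphi_0\) makes a non-negative contribution.

\emph{The term \(\varphi_\infty\).} Take \(q=1\), \(k=0\) and \(\alpha_1=\sqrt{\alpha^2+1}\sim\alpha\). The function
\[
V=\frac{\psi(\alpha)\psi(-\alpha_1)-\psi(\alpha_1)\psi(-\alpha)}{\sigma(\alpha)}=\frac{e^{-h/2}P\Theta}{\sigma}
\]
is odd in \(\alpha\) and holomorphic for \(|E|>X/2\). For fixed \(L\) and \(\varepsilon\) it is bounded on large regular circles: so are \(h\), \(Q\) and \(\Psi\), and so are \(\sigma_+(\pm\alpha)\sigma_+(\mp\alpha_1)/\sigma(\alpha)\), because \(\sigma(\alpha_1)=\sigma(\alpha)\). Hence \(\log|V|\) is subharmonic also at infinity, and \(\int\log|V|\,\Delta\varphi_\infty\ge0\). The function \(\Delta\varphi_\infty\) is \(O(X^{-2}\log J)\) and is supported in \(X\le|E|\le2X\). There \(|h|\le CJ^{1-\delta/2}\). Covering this annulus by discs and using Lemma~\ref{lem:theta}, we get \(\int w\Delta\varphi_\infty\ge-CJ^{1-\delta/2}\log J\).

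\emph{Discs with \(|E_0-N|\le3W\).} There are \(O(1)\) of these, each containing \(O(W)\) simple poles of \(P/\sigma\). They contribute at least \(-CW\log J\).

\emph{Discs with \(0<E_0<N-3W\).} These contain no pole, so their contribution is non-negative.

In all other discs \(P\Theta/\sigma\) is holomorphic, so that
\[
\int w\,\Delta\varphi_i\ge-\int\log|\Theta|\,\Delta\varphi_i .
\]

\emph{Discs with \(E_0<0\).} Take \(q=1\), \(k=0\) and \(\im\sqrt E>0\). Then \(\re h>0\), so \(\max(0,\re h)\) is harmonic. By Lemma~\ref{lem:theta} each disc contributes at least \(-CJ^{0.91}\log J\).

\emph{Discs with \(E_0>N+3W\).} Take \(\re\sqrt E>0\). By Dirichlet's approximation theorem there are \(q\le J^{2\delta}\) and \(k=O(J^{4\delta})\) with
\[
\Bigl|\frac{qL}{8\pi E_0^{3/2}}+k\Bigr|\le J^{-2\delta}.
\]
Then \(h'(E_0)=O(J^{-2\delta})\) and \(\re h(E_0)=O(J^{4\delta})\), while \(Wh''=O(J^{-5\delta/2})\) on \(2\B\). Hence \(\re h=O(WJ^{-2\delta})\) on \(2\B\). By Lemma~\ref{lem:theta} each disc contributes at least \(-CWJ^{-2\delta}\log J\).

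Together the discs contribute at least \(-CJ^{1-\delta}\log J\), and the lemma follows.
\end{proof}

\subsection{A differential equation in \(\mu\)}
It remains to compare \(m(2Y)\) with the known value \(F(0)\). For this we must exclude zeros of \(F\) extremely close to the origin, and we do so by letting \(\mu\) vary. Let \(\psi^{\rm ev}\) be the even part of \(\psi\).

\begin{lem}\label{lem:ode}
For \(\mu\in\K\) outside a set of area \(O(J^{-6})\), we have \(\tau[v]\ne0\) and \(|\psi^{\rm ev}(\alpha)|\le3|\psi(0)|\) for \(|\alpha|\le J^{-7}\).
\end{lem}

\begin{proof}
Put \(\Phi_\pm=\tau[\pm vb_\alpha]/\tau[\mp v]\) and \(\psi_\pm=e^{i\alpha L/2}\sigma_+Q\Phi_\pm\). Then \(\psi_+/\psi\) does not depend on \(\alpha\). The operator
\[
\D=\alpha\partial_\mu+\tfrac12\partial_\alpha
\]
annihilates \(\sigma\) and is tangent to the curves \(\alpha=\pm\kappa_j(\mu)\). It follows from \(\D\sigma=0\) that \(\D\log\sigma_+\) is even. It is bounded in \(\overline\Pi\), so by Liouville's theorem it does not depend on \(\alpha\). Neither does \(\D\log(\alpha\pm\kappa_j)=\pm1/(2\kappa_j)\). By \eqref{eq:poles}, therefore,
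\[
\D\psi_\pm=e^{i\alpha L/2}\sigma_+Q\,\tilde\Phi,\qquad
\tilde\Phi=p_\pm(\mu)+\sum_{j\ \rm active}\frac{\gamma_j}{\alpha+\kappa_j},
\]
with rapidly decreasing \(\gamma_j\). Differentiating \(\psi_\pm(-\kappa_j)=\mp s\psi_\pm(\kappa_j)\) in \(\mu\) shows that \(\D\psi_\pm\) satisfies this relation with the opposite sign. That is, \(\gamma_j=\mp v_j\tilde\Phi(\kappa_j)\). These are linear equations for the \(\tilde\Phi(\kappa_j)\) with determinant \(\tau[\pm v]\), and \(p_\pm\Phi_\mp\) solves them. Hence
\begin{equation}\label{eq:lax}
\D\psi_\pm=p_\pm\psi_\mp .
\end{equation}
Evaluating \eqref{eq:lax} at \(\alpha=0\) and at \(\alpha=\kappa_{-1}\) gives
\begin{equation}\label{eq:p}
p_\pm=\frac{\psi_\pm'(0)}{2\psi_\mp(0)},\qquad
p_+p_-=\kappa_{-1}^2\,\frac{d\log\psi_+(\kappa_{-1})}{d\mu}\,\frac{d\log\psi_-(\kappa_{-1})}{d\mu}.
\end{equation}

Consider the eight holomorphic functions of \(\mu\)
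\[
\tau[\mp v],\quad \tau[\mp v]\psi_\pm(0),\quad \tau[\mp v]\psi_\pm'(0),\quad \tau[\mp v]\psi_\pm(\kappa_{-1}).
\]
By Lemma~\ref{lem:size}(a) and Cauchy's estimate, their moduli are at most \(e^{CJ^2}\) on compact subsets of the strip. By Lemma~\ref{lem:size}(b) they are at least \(e^{-CJ^2}\) at \(\mu_*\). For the third pair, note that (b) holds for all \(\nu\) in a fixed disc and that \((\log Q)'(0)=O(\sqrt J)\), so \(\psi_\pm'(0)/\psi_\pm(0)=iL/2+O(\sqrt J)\) at \(\mu_*\).

By (C), these functions have \(O(J^2)\) zeros near \(\K\). Remove the discs of radius \(J^{-4}\) about the zeros, and let \(\mu_0\) be a remaining point of \(\K\). For \(|\mu-\mu_0|\le J^{-7}\) the eight logarithmic derivatives are \(O(J^6)\), again by (C). By \eqref{eq:p}, in this disc \(p_\pm\) and \(\psi_+(0)\) vary by factors \(1+o(1)\), and \(p_+p_-=O(J^{12})\).

Let \(|\alpha_0|\le J^{-7}\), and restrict \eqref{eq:lax} to the curve \(\alpha=t\), \(\mu=\mu_0-\alpha_0^2+t^2\). It becomes \(d\psi_\pm/dt=2p_\pm\psi_\mp\). The coefficients are even in \(t\), so the even part \(y_1\) of \(\psi_+\) and the odd part \(y_2\) of \(\psi_-\) satisfy
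\[
y_1'=2p_+y_2,\qquad y_2'=2p_-y_1,\qquad y_2(0)=0 .
\]
Since \(|\alpha_0|^2\sup|p_+|\sup|p_-|=O(J^{-2})\), we get \(|y_1(\alpha_0)|\le2|y_1(0)|\le3|\psi_+(0,\mu_0)|\).
\end{proof}

\subsection{The main estimate}

\begin{lem}\label{lem:g}
For \(\mu\in\K\) outside a set of area \(O(J^{-6})\), we have \(|g(E)|\le\exp(J^{1-\delta/5})\) at all regular points with \(|E|\le(A+1)J\).
\end{lem}

\begin{proof}
Put \(K_0=J^{1-\delta/3}\), \(K_1=J^{1-\delta/4}\) and \(\rho=K_1/L\). At regular points \(|\sigma|\ge c\) and \((\log|\sigma|)_W\le\log|\sigma|+CW\). So Lemma~\ref{lem:max} gives
\begin{equation}\label{eq:g1}
\log|g(E)|\le m(2Y)+CK_0 .
\end{equation}
It also gives \(m(10Y)\le m(2Y)+CK_0\). By the three circles theorem,
\begin{equation}\label{eq:g2}
m(2Y)\le 2\log M_\rho+CK_0\log J,\qquad M_\rho=\max_{|\alpha|\le\rho}|F| .
\end{equation}
By Jensen's formula \(P\), and hence \(F\), has \(O(K_0)\) zeros with \(|\alpha|^2\le Y\). The other terms of \eqref{eq:rep} vary by \(O(X/\sqrt Y)=O(K_0)\) on \(|\alpha|\le1\). There \(|F|\) is thus the modulus of a polynomial of degree \(O(K_0)\), up to a factor \(e^{O(K_0)}\). By Bernstein's inequality for the growth of polynomials, \(|F|\le M_\rho e^{CK_0}\) for \(|\alpha|\le2\rho\), and \(|F(\alpha_*)|\ge M_\rho e^{-CK_0}\) at some \(\alpha_*\in-i[\rho/2,\rho]\).

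Now \(|\psi(\alpha_*)|\ge M_\rho e^{K_1/4-CK_0}\) and \(|\psi(-\alpha_*)|\le M_\rho\). So for large \(L\)
\[
|\psi^{\rm ev}(\alpha_*)|\ge M_\rho,\qquad \max_{|\alpha|\le2\rho}|\psi^{\rm ev}|\le M_\rho e^{CK_1}.
\]
By the three circles theorem, the maximum of \(|\psi^{\rm ev}|\) on \(|\alpha|\le J^{-7}\) is at least \(M_\rho e^{-CK_1\log J}\). By Lemma~\ref{lem:ode} it is at most \(3|F(0)|\le C\). Hence \(\log M_\rho\le CK_1\log J\), and we conclude by \eqref{eq:g1} and \eqref{eq:g2}.
\end{proof}

For \(T\subset\{0,\dots,\lfloor AJ\rfloor-1\}\) let \(v^T\) be the admissible weights of level \(\lfloor AJ\rfloor\) with \(Q=Q_T\) and sign \(s\). Repeated use of \eqref{eq:remove} gives
\begin{equation}\label{eq:expand}
\tau[sv^0]=\sum_Tc_T[sv^0]\,\tau[v^T].
\end{equation}

\begin{prop}\label{prop:nocancel}
For each \(T\), and for \(\mu\in\K\) outside a set of area \(O(J^{-5})\),
\[
\log|\tau[sv^0]|\ge\log\bigl|c_T[sv^0]\,\tau[v^T]\bigr|-CJ^{2-\delta/5}.
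\]
\end{prop}

\begin{proof}
Let \(v\) be the weights of level \(N\) met on the way from \(sv^0\) to \(v^T\). Denote the two terms in \eqref{eq:remove} by \((1-\xi)\tau[v]\) and \(\xi\tau[v]\). The weights \(v'=vb_{\kappa_N}\) are admissible of level \(N+1\). Let \(g\) and \(g_1\) be the functions belonging to \(v\) and \(v'\). Then \(g_1\) is holomorphic at \(\kappa_N^2\), and
\[
\operatorname*{Res}_{E=\kappa_N^2}g=-2\kappa_Nv_N\frac{\tau[v']^2}{\tau[v]^2},\qquad
g_1(\kappa_N^2)=\frac{\tau[vb_{\kappa_N}^2]\,\tau[\tilde v]}{\tau[v']^2}.
\]
The product of these numbers is \(-4\kappa_N^2\xi(1-\xi)\). Each is bounded by Lemma~\ref{lem:g}, applied on the circle \(|E-\kappa_N^2|=1/4\). So \(|\xi|\) and \(|1-\xi|\) are at most \(C\exp(J^{1-\delta/5})\) outside a set of area \(O(J^{-6})\). There are at most \(AJ\) steps.
\end{proof}

\section{Distribution of the eigenvalues}\label{sec:weyl}

We now find the largest coefficient in \eqref{eq:expand}. Put \(y=-\im\mu\). For functions on \((0,\infty)\) with \(0\le n(t)\le2t\) and \(n=O(t^{-3})\) at infinity, define
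\[
\E_y(n)=\frac y2\int_0^\infty\frac{n(t)}t\,dt+\iint\log\Bigl|\frac{t-t'}{t+t'}\Bigr|\,n(t)n(t')\,dt\,dt' .
\]
Uniformly on \(\K\), for distinct \(j,k\in[0,AJ)\),
\begin{align*}
\log\Bigl|\frac{v_j^0}{2\kappa_j}\Bigr|&=\frac{Ly}{2\sqrt{j+1}}+O\Bigl(\log L+\frac L{(j+1)^{3/2}}\Bigr),\\
\log|b_{\kappa_k}(\kappa_j)|&=\log\frac{|j-k|}{(\sqrt{j+1}+\sqrt{k+1})^2}+O\Bigl(\frac1{\sqrt{(j+1)(k+1)}}\Bigr).
\end{align*}
Let \(n_T(t)=2t\) if \(\lfloor Jt^2\rfloor\in T\), and \(n_T(t)=0\) otherwise. Comparing sums with integrals, we get
\begin{equation}\label{eq:energy}
\log|c_T[sv^0]|=J^2\E_y(n_T)+O(J^{3/2})
\end{equation}
uniformly in \(T\).

\begin{lem}\label{lem:var}
The maximum of \(\E_y\) is
\[
\E(y)=\frac{9\pi}{32}(4\pi)^{-1/3}\max(y,0)^{4/3}.
\]
\end{lem}

\begin{proof}
For \(y\le0\) the maximum is attained at \(n=0\). Otherwise write \(y=4\pi t_0^3\). In the upper half-plane consider
\[
G(t)=\frac{\pi t_0^3}{t^2}-2\pi it+2\pi i\sqrt{t^2-t_0^2}\,\Bigl(1+\frac{t_0^2}{2t^2}\Bigr),
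\]
with the root asymptotic to \(t\). This function is bounded, is \(O(t^{-2})\) at infinity, and has \(G(0)=-3\pi t_0/2\). So \(G(t)=\int_{\mathbb R}n_*(t')(t-t')^{-1}dt'\), where \(n_*=-\im G/\pi\) is odd. Explicitly, \(n_*=2t\) on \((0,t_0)\), and
\[
n_*=2t-2\sqrt{t^2-t_0^2}\,\Bigl(1+\frac{t_0^2}{2t^2}\Bigr)=O(t^{-3})\qquad(t>t_0).
\]
We have \(0\le n_*\le2t\), because \((1-x)(1+x/2)^2\le1\) for \(0\le x\le1\).

The first variation of \(\E_y\) at \(n_*\) is
\[
\phi(t)=\frac y{2t}+2\int_0^\infty\log\Bigl|\frac{t-t'}{t+t'}\Bigr|n_*(t')\,dt' .
\]
It vanishes at infinity, and \(\phi'=2\re G-y/(2t^2)\) is zero for \(t>t_0\) and negative for \(t<t_0\). So \(\phi(n-n_*)\le0\) for every competitor \(n\). The quadratic part of \(\E_y\) is minus the Green energy of a half-plane, so it is negative semidefinite. Hence \(n_*\) is a maximiser.

The linear part of \(\E_y(n_*)\) is \(-yG(0)/4=3\pi yt_0/8\). Replacing \(n_*(t)\) by \(xn_*(t/x)\) multiplies the linear part by \(x\) and the quadratic part by \(x^4\). Since \(x=1\) is optimal, \(\E_y(n_*)\) is three quarters of its linear part.
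\end{proof}

\begin{thm}\label{thm:weyl}
As \(\omega\to\infty\),
\begin{equation}\label{eq:main}
\Bigl(\frac2\omega\Bigr)^{2/3}\log|\det(I-z\mathcal F_\omega)|\longrightarrow\frac94\bigl(\log^+|z|\bigr)^{4/3}
\quad\text{in }L^1_{\rm loc}(\mathbb C).
\end{equation}
For \(0<r<1\) and \(0<\theta_2-\theta_1\le2\pi\), the number of eigenvalues of \(\mathcal F_\omega\) with \(|\lambda|>r\) and \(\theta_1\le\arg\lambda<\theta_2\) is asymptotic to
\[
\frac{\theta_2-\theta_1}{2\pi}\cdot3\Bigl(\frac\omega2\Bigr)^{2/3}\Bigl(\log\frac1r\Bigr)^{1/3}.
\]
The spectrum of \(\mathcal F_\omega\) converges to the closed unit disc in the Hausdorff metric.
\end{thm}

\begin{proof}
The sum \eqref{eq:expand} has at most \(2^{AJ}\) terms. By \eqref{eq:energy} and Lemmas~\ref{lem:size}(a) and~\ref{lem:var},
\[
J^{-2}\log|\tau[sv^0]|\le\E(y)+C'/A+o(1)\quad\text{on }\K .
\]
For the lower bound fix \(y_0\) and \(\eta>0\). If \(A\) is large, cutting off the maximiser of \(\E_{y_0}\) at \(\sqrt A\) changes its energy by less than \(\eta\). Choose sets \(T=T(L)\) for which \(n_T\) converges weakly to this truncation. By \eqref{eq:energy}, for large \(L\) and all \(y\) in a neighbourhood of \(y_0\) independent of \(A\),
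\[
J^{-2}\log|c_T[sv^0]|\ge\E(y)-3\eta .
\]
By Lemma~\ref{lem:size}(a),(b) and (C), the norm of \(J^{-2}\log|\tau[v^T]|\) in \(L^1(\K)\) is at most \(C''/A\), with \(C''\) independent of \(A\). Apply Proposition~\ref{prop:nocancel}, cover \(\K\) by finitely many such neighbourhoods, and let \(L\to\infty\), then \(A\to\infty\), then \(\eta\to0\). We find that \(J^{-2}\log|\tau[sv^0]|\to\E(y)\) in measure on \(\K\), for both signs \(s\).

The exponential factor in \eqref{eq:D} is \(e^{O(L)}\), and \(L=o(J^2)\). So \(J^{-2}\log|D|\to2\E(y)\) locally in measure on \(\mathbb C\setminus[0,\infty)\), where \(2\pi y=\log|z|\). By Lemma~\ref{lem:size}(c) and (D), the convergence holds in \(L^1_{\rm loc}(\mathbb C)\).

This has been proved for \(D(z,L+i\varepsilon)\) with any choice of \(\varepsilon=\varepsilon(L)\in(0,L^{-2})\). For fixed \(L\), \(\log|D(\cdot,L+i\varepsilon)|\to\log|D(\cdot,L)|\) in \(L^1_{\rm loc}\) as \(\varepsilon\to0\). So it holds for real \(L\) as well. Since \(J^2=16\pi^{2/3}(\omega/2)^{2/3}\), we obtain \eqref{eq:main}.

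Apply \(\frac1{2\pi}\Delta\) to \eqref{eq:main}. The normalised counting measures of the points \(z=1/\lambda\) converge vaguely to an absolutely continuous, rotation invariant measure, which gives mass \(3(\log R)^{1/3}\) to the disc \(|z|<R\) for \(R>1\). This proves the counting formula. The limiting density is positive throughout \(|z|>1\), and all eigenvalues lie in the unit disc. This proves the last statement.
\end{proof}

In particular, order the eigenvalues by decreasing modulus. If \(n/\omega^{2/3}\to x\), then the modulus of the \(n\)th one tends to \(\exp(-4x^3/27)\).

\section{The dominant eigenvalues}\label{sec:dom}

Near \(\lambda=1\) only one wave has to be removed, and the iteration for all the others converges. In this section \(L\) is real, \(\mu\) is small and \(\kappa=\kappa_0\). The function \(\sigma(\alpha)(\alpha^2-i)/(\alpha^2-\mu)\) has no zeros on \(\Gamma\), even at \(\mu=0\). Factorising it gives
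\[
\sigma_+(\alpha)=(\alpha+\kappa)\tilde\sigma(\alpha),
\]
where \(\tilde\sigma\) is holomorphic in \(\mu\) near zero, holomorphic and non-zero for \(\alpha\) near \(\overline\Pi\), and independent of \(\vartheta\). It follows that
\[
\frac{v_0^0}{2\kappa}=-e^{i\kappa L}\frac{\tilde\sigma(\kappa)}{\tilde\sigma(-\kappa)} .
\]
At \(\mu=0\) the factor \(\sigma_+\) becomes
\[
\varsigma(\alpha)=\exp\frac1{2\pi i}\int_{\mathbb R}\frac{\log(1-e^{-2\pi t^2})}{t-e^{i\pi/4}\alpha}\,dt .
\]
Here \(2\log|\varsigma|\) is the Poisson integral of a negative function, so \(|\varsigma|<1\) in \(\Pi\). The function \(\log(2\pi t^2)\) contributes exactly \(1/\alpha\) to \((\log\varsigma)'\). Subtracting it, we find at \(\mu=0\)
\begin{equation}\label{eq:zeta}
(\log\tilde\sigma)'(0)=\frac{e^{i\pi/4}}{2\pi i}\int_{\mathbb R}\log\frac{1-e^{-2\pi t^2}}{2\pi t^2}\,\frac{dt}{t^2}=(1-i)\zeta(\tfrac12).
\end{equation}
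The last step uses integration by parts and the classical formula \(\int_0^\infty x^{-1/2}\bigl(\frac1{e^x-1}-\frac1x\bigr)dx=\sqrt\pi\,\zeta(\frac12)\).

For \(s=\pm1\) put \(w_j=\varsigma(\sqrt j)^2e^{iL\sqrt j}/(4\pi i\sqrt j)\) and
\begin{multline}\label{eq:beta}
\beta_s(L)=-2(1+i)\zeta(\tfrac12)\\
-2i\sum_{m\ge1}(-s)^m\sum_{j_1,\dots,j_m\ge1}
\frac{w_{j_1}\cdots w_{j_m}}{\sqrt{j_1}\,(\sqrt{j_1}+\sqrt{j_2})\cdots(\sqrt{j_{m-1}}+\sqrt{j_m})\sqrt{j_m}} .
\end{multline}
The \(m\)th term describes \(m\) passages between the ends. By \eqref{eq:hilbert} and \(|\varsigma|<1\), the sum of the moduli of all terms on the second line is at most \(\zeta(\frac32)/\pi<0.84\). Since \(-2\zeta(\frac12)=2.920\ldots\), we have
\begin{equation}\label{eq:imbeta}
2.08<\im\beta_s<3.77 .
\end{equation}
All those terms have positive frequencies in \(L\), and the coefficient of \(e^{iL}\) is \(s\varsigma(1)^2/2\pi\ne0\). So \(\beta_s\) is uniformly almost periodic with mean \(-2(1+i)\zeta(\frac12)\), and \(\im\beta_s\) is not constant.

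\begin{thm}\label{thm:dom}
For each fixed \(n\ge1\) and large \(\omega\), the operator \(\mathcal F_\omega\) has a simple eigenvalue \(\lambda_n\) satisfying \eqref{eq:dom}, with \(\beta_{\pm1}\) given by \eqref{eq:beta}. For each \(C_0\) there is \(n_0\) such that, for large \(\omega\), every eigenvalue with \(|\lambda|\ge1-C_0L^{-3}\) is one of \(\lambda_1,\dots,\lambda_{n_0}\). The spectral radius is \(|\lambda_1|\), and
\[
L^3(1-|\lambda_1|)=4\pi^3\im\beta_{-1}(L)+O(1/L)
\]
has no limit as \(\omega\to\infty\).
\end{thm}

\begin{proof}
Consider the region \(|\kappa|\le\eta\), \(|\im\mu|\le L^{-3/2}\), with \(\eta\) small. Let \(\tilde v\) be \(v^0\) with the index \(0\) omitted. It satisfies \eqref{eq:small} with \(j_0=1\) and \(\eta\) replaced by \(C\eta\). So \(\|\bS[\tilde v]\|\le2/3\) and \(\tau[s\tilde v]\ne0\). Put \(\mathbf a=(\sqrt{v_j^0}/(\kappa+\kappa_j))_{j\ne0}\). Taking the Schur complement gives
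\[
\tau[sv^0]=\tau[s\tilde v]\bigl(1-se^{i\kappa(L+B_s(\kappa))}\bigr),
\]
where \(B_s\) is defined, using the principal logarithm, by
\[
e^{i\kappa B_s(\kappa)}=\frac{\tilde\sigma(\kappa)}{\tilde\sigma(-\kappa)}
\Bigl(1-2s\kappa\,\mathbf a^{\sf T}(I+s\bS[\tilde v])^{-1}\mathbf a\Bigr).
\]
These statements pass from \(L+i\varepsilon\) to real \(L\) by convergence in trace norm and by dominated convergence in the Neumann series. By \eqref{eq:zeta},
\[
B_s(\kappa)=-2(1+i)\zeta(\tfrac12)+2is\,\mathbf a^{\sf T}(I+s\bS[\tilde v])^{-1}\mathbf a+O(\kappa).
\]
The estimate leading to \eqref{eq:imbeta} shows that \(B_s\) is bounded and \(\im B_s\ge2\), provided \(\eta\) is small. By \eqref{eq:D}, with a suitable \(\vartheta\), the eigenvalues in the region are given by
\begin{equation}\label{eq:quant}
\kappa\bigl(L+B_s(\kappa)\bigr)=\pi n,\qquad s=(-1)^n .
\end{equation}
Here \(n\ge1\), because \(\kappa\in\Pi\).

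For \(|\kappa|\le C/L\) and \(j\ge1\) we have \(v_j^0=w_j(1+O(1/L))\) uniformly, and the weights with \(j<0\) are exponentially small. Hence \(B_s(\kappa)=\beta_s(L)+O(1/L)\). By Rouch\'e's theorem, for fixed \(n\) equation \eqref{eq:quant} has exactly one root in such a disc, namely \(\kappa=\pi n/(L+\beta_s(L))+O(L^{-3})\). As \(\log\lambda=-2\pi i\kappa^2\), this gives a simple eigenvalue satisfying \eqref{eq:dom}. Any solution of \eqref{eq:quant} has \(-\log|\lambda|\ge cn^2L^{-3}\). So within the region the condition \(|\lambda|\ge1-C_0L^{-3}\) bounds \(n\).

It remains to exclude such eigenvalues when \(\lambda_0=\lambda/|\lambda|\) stays a fixed distance from \(1\). For small \(c_2\), the set
\[
\Sigma=\{\alpha\in\mathbb R:|e^{-2\pi i\alpha^2}-\lambda_0|\le c_2/L\}
\]
then has measure at most \(Cc_2/L\) in each unit interval. The Fourier transform of an eigenfunction satisfies \(\|\hat u'\|\le L\|\hat u\|\), so
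\[
\int_\Sigma|\hat u|^2\le\frac{Cc_2}L\sum_{m\in\mathbb Z}\max_{[m,m+1]}|\hat u|^2
\le\frac{Cc_2}L(1+2L)\|\hat u\|^2\le\frac12\|\hat u\|^2 .
\]
Hence \(\|(U-\lambda_0)u\|\ge c/L\). By \eqref{eq:loss}, \(1-|\lambda|\ge cL^{-2}\), as required.

Finally, \eqref{eq:dom} gives \(\log|\lambda_n|=-4\pi^3n^2L^{-3}\im\beta_{(-1)^n}+O(L^{-4})\). By \eqref{eq:imbeta}, \(\lambda_1\) has the largest modulus. An almost periodic function which is not constant has no limit.
\end{proof}

\section{Conclusion}

For the Fox--Li operator a single scalar factorisation is enough to determine both the distribution of the eigenvalues and the dominant modes. A typical eigenvalue involves of order \(\omega^{1/3}\) interacting waves, and the logarithm of the determinant is of the order of the square of this number. This explains the exponent \(2/3\). For the dominant modes, the higher waves omitted in Vainshtein's formula enter at the same order as the loss itself.

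We have not treated eigenvalues whose moduli tend to zero as \(\omega\) grows, or the local spacing in the bulk. Section~\ref{sec:cancel} relies mainly on the symbol being a function of \(\alpha^2-\mu\) whose zeros are equally spaced in that variable. It would be natural to try the same approach for circular mirrors and for several collinear mirrors.

\end{document}
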